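\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\cp{\mathbb{CP}}
\newcommand\Igot{\mathfrak{I}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\begin{center}
{\bf\Large Complete minimal surfaces of finite total curvature:\\[1mm] Prescribing the topology and the ends}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
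We determine which topological types, orientable or not, and which multiplicities of the ends occur for complete minimal immersions of finite total curvature in $\R^3$. The only obstructions are a classical parity condition and the uniqueness of the plane and the catenoid. One case is left undecided: a single end of multiplicity three on a non-orientable surface of genus at least three. As a consequence, we find all possible values of the total curvature for every topological type, with at most one value in doubt.

\smallskip
\noindent{\bf Keywords}\hspace*{0.1cm}
Minimal surface, non-orientable surface, finite total curvature, Jorge--Meeks formula, spinor representation, period problem.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53A10, 53C42, 30F30.
}

\section{Introduction}\label{sec:intro}

Complete minimal surfaces of finite total curvature in $\R^3$ have a simple set of discrete invariants; see \cite{LM99} for a survey. By theorems of Huber \cite{Huber} and Chern and Osserman \cite{CO}, the domain of such an immersion $X$ is conformally $N\setminus\{p_1,\ldots,p_k\}$ for a closed surface $N$, and $\partial X$ has a pole of some order $m_j+1\ge2$ at each $p_j$. Jorge and Meeks \cite{JM} showed that, seen from far away, the end $p_j$ is a plane covered $m_j$ times. The number $m_j$ is called the \emph{multiplicity} of the end; it equals $1$ exactly when the end is embedded. These invariants determine the total curvature:
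\begin{equation}\label{eq:JM}
\int K\,dA=2\pi\Big(\chi(N)-\sum_{j=1}^k(m_j+1)\Big).
\end{equation}
The basic existence problem of the theory is to decide which data $(N;m_1,\ldots,m_k)$ occur.

Two obstructions have been known since the early 1980s. The first is that the total curvature is congruent to $2\pi\chi(N)$ modulo $4\pi$; for non-orientable surfaces this was discovered by Meeks \cite{Meeks}. The second is Schoen's theorem \cite{Schoen} that the catenoid is the only example with two ends, both embedded.

On the existence side, most work has concerned one list of multiplicities at a time, with symmetries used to reduce the period problem. For orientable surfaces, the list $(1,1,1)$ was realized in every positive genus by Costa \cite{Costa} and Hoffman and Meeks \cite{HM}. The list $(3)$ was realized in genus one and two by Chen and Gackstatter \cite{CG}, and in every genus by Sato \cite{Sato} and Weber and Wolf \cite{WW}. Fujimori and Shoda \cite{FS} obtained two-ended surfaces of least total curvature in genus one and in even genus. Higher genus surfaces with the list $(1,3)$ are the subject of recent work by Bardhan, Biswas, Fujimori, and Kumar \cite{BBFK}. Much less is known without orientability. The main examples are the M\"obius strip of Meeks \cite{Meeks}, the Klein bottle of L\'opez \cite{Lopez}, the punctured projective planes of Oliveira \cite{Oliveira}, Kusner \cite{Kusner}, and Hamada and Kato \cite{HK}, and the highly symmetric one-ended surfaces of L\'opez and Mart\'in \cite{LM95}.

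Approximation theory gives an answer of a different nature. Alarc\'on and L\'opez proved that every finitely punctured closed conformal surface carries a complete minimal immersion of finite total curvature, first in the orientable case \cite{AL22} and recently in the non-orientable one \cite{AL26}. Their method creates poles of uncontrolled order at the ends, so it gives no information on the multiplicities or on the total curvature.

In this paper we let the conformal structure vary, and show that the two classical obstructions are the only ones, except possibly for one list on non-orientable surfaces.

\begin{theorem}\label{th:main}
Let $N$ be a closed connected surface, orientable or not, let $p_1,\ldots,p_k\in N$ $(k\ge1)$ be distinct points, and let $m_1,\ldots,m_k$ be positive integers. If $N$ is non-orientable of genus at least $3$, assume that $(m_1,\ldots,m_k)\neq(3)$. There is a complete minimal immersion $N\setminus\{p_1,\ldots,p_k\}\to\R^3$ of finite total curvature, with an end of multiplicity $m_j$ at each $p_j$, if and only if the following conditions hold.
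\begin{enumerate}[\rm (i)]
\item The number of even integers among $m_1,\ldots,m_k$ is even.
\smallskip
\item If $(m_1,\ldots,m_k)$ is $(1)$ or $(1,1)$, then $N$ is the sphere.
\end{enumerate}
\end{theorem}

The immersions have no branch points. For the list $(3)$, and for the list $(1,1,1)$ on orientable surfaces of positive genus, we rely on the examples quoted above. Apart from these, the plane, and the catenoid, every case is constructed here by a single method that imposes no symmetry.

By \eqref{eq:JM}, the theorem determines the possible total curvatures.

\begin{corollary}\label{co:curvature}
Let $N$ be a closed connected surface and $k\ge1$. The total curvatures of the complete minimal immersions of finite total curvature of $N$ minus $k$ points into $\R^3$ are the numbers
\[
2\pi\big(\chi(N)-2k\big)-4\pi r,
\]
where $r$ ranges over the following integers.
\begin{enumerate}[\rm (a)]
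\item All $r\ge0$, if $k\ge3$ or $N$ is the sphere.
\item All $r\ge1$, if $k=2$ and $N$ is not the sphere.
\item All $r\ge1$, if $k=1$ and $N$ is orientable of positive genus, the projective plane, or the Klein bottle.
\item All $r\ge2$, and possibly $r=1$, in the remaining cases.
\end{enumerate}
\end{corollary}

Thus the Chern--Osserman bound $r\ge 0$ is attained by every topological type with at least three ends. With two ends, the least total curvature allowed by Schoen's theorem is attained in every genus, orientable or not, by each of the lists $(1,3)$ and $(2,2)$. A one-ended non-orientable surface of genus $h$ can have total curvature $-2\pi(h+4)$, and the only smaller absolute value that could occur is $2\pi(h+2)$. We do not decide whether it occurs for $h\ge3$. For $h=3$, this question also arises in the classification of minimal surfaces of Morse index two \cite{TGM}. Our method needs a deformation of the surface other than similarities, and for the list $(3)$ none is expected.

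The main tool is Lemma \ref{lem:handles} in Section \ref{sec:handles}. It says that if a family of minimal surfaces passes through a self-tangency, then \emph{any number} of handles can be attached there without changing the ends. The handles are catenoidal necks placed at the zeros of a Hermite polynomial. Whether the result is orientable depends on how the two sheets touch. This reduces Theorem \ref{th:main} to finding self-tangent spheres and projective planes. In Section \ref{sec:proof} we show that this property survives when ends are added or enlarged, and we verify it for five basic lists by deforming explicit branched covers of the plane.

Several ingredients come from earlier work. We use the spinor representation as developed by Kusner and Schmitt \cite{KS}. Joining tangent minimal surfaces by one catenoidal neck goes back to Mazzeo, Pacard, and Pollack \cite{MPP}. Opening nodes and solving balancing equations for several necks is the method of Traizet \cite{Traizet}, and Hermite configurations were used by Traizet and Weber \cite{TW} for helicoidal surfaces. Our nearly flat families are modelled on the L\'opez--Ros deformation \cite{LR}.

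\section{Preliminaries and notation}\label{sec:prelim}

We write $\Re$ and $\Im$ for real and imaginary parts, and $e_3=(0,0,1)$. The genus of a closed non-orientable surface $N$ is $2-\chi(N)$. A conformal minimal immersion $X$ of a finitely punctured closed conformal surface is complete and of finite total curvature whenever $\partial X$ has a pole at each puncture. The multiplicity of an end is then the order of the pole minus one.

\subsection{Spinors}
For $\xi,\eta\in\C^2$ put
\[
\sigma(\xi,\eta)=\big(\xi_1\eta_1-\xi_2\eta_2,\ i(\xi_1\eta_1+\xi_2\eta_2),\ \xi_1\eta_2+\xi_2\eta_1\big),
\qquad J\xi=(-\bar\xi_2,\bar\xi_1),
\]
and $\sigma(\xi)=\sigma(\xi,\xi)$. Then $J^2=-1$ and $\sigma(J\xi)=-\overline{\sigma(\xi)}$. The vector
\[
h(\xi):=\sigma(\xi,J\xi)=\big(-2\Re(\xi_1\bar\xi_2),\ 2\Im(\xi_1\bar\xi_2),\ |\xi_1|^2-|\xi_2|^2\big)
\]
is real. For $\xi\ne0$, the vectors $\Re\sigma(\xi)$, $\Im\sigma(\xi)$, $h(\xi)$ form an orthogonal basis of $\R^3$. The group $SU(2)$ commutes with $J$ and acts on $\sigma$ and $h$ through the rotations of $\R^3$.

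Let $f=(f_1,f_2)$ be a nowhere vanishing holomorphic function of a local coordinate $w$. Then $X=\Re\int\sigma(f)\,dw$ is a conformal minimal immersion with unit normal $h(f)/|f|^2$, and
\begin{equation}\label{eq:X}
X_1+iX_2=\overline{\int f_1^2\,dw}-\int f_2^2\,dw,\qquad X_3=2\,\Re\int f_1f_2\,dw .
\end{equation}
In the coordinate $\bar w$, the same immersion has the spinor $iJf$, which gives the opposite normal.

\subsection{Rational data on the sphere and the projective plane}\label{ss:data}
Fix $\eps\ge0$. If $\eps=0$, let $N_\eps=\cp^1$ and put $\psi^*=0$ for every $\C^2$-valued function $\psi$. If $\eps>0$, let
\[
\Igot(z)=-\eps^2/\bar z,\qquad N_\eps=\cp^1/\Igot,\qquad \psi^*(z)=\frac{i\eps}{z}\,J\psi(\Igot(z)).
\]
In this case $N_\eps$ is the projective plane and $\psi^{**}=\psi$. For $p\in\C$ with $|p|>\eps$, set
\[
\ell_p(z)=\Big(1-\frac zp\Big)\Big(1+\frac{\eps^2}{\bar p\,z}\Big).
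\]
When $\eps>0$ we have $\ell_p\circ\Igot=\overline{\ell_p}$, and so $(\ell_p\psi)^*=\ell_p\psi^*$.

Fix integers $\nu_1,\ldots,\nu_k\in\{-1,2,3,4,\ldots\}$, called \emph{weights}, with $\sum_j\nu_j=2d+2$ for an integer $d\ge0$. A \emph{datum} $\lambda=(P,p_1,\ldots,p_k)$ consists of a polynomial $P\colon\C\to\C^2$ of degree at most $d$ and of distinct points with $|p_j|>\eps$. We regard $P$ as a section of $\Ocal(d)^2$ over $\cp^1$. The datum determines
\begin{equation}\label{eq:Phi}
\psi=P+P^*,\qquad \rho=\prod_{j=1}^k\ell_{p_j}^{-\nu_j},\qquad \Phi=\sigma(\psi)\,\rho\,dz .
\end{equation}
For $\eps>0$, the spinors $\psi$ are exactly the Laurent polynomials with exponents in $[-d-1,d]$ that satisfy $\psi^*=\psi$. This identity implies $\Igot^*\Phi=\overline\Phi$, so $\Re\Phi$ descends to $N_\eps$.

We call $\psi$ \emph{zero-free} if $P$ has degree $d$ and $\psi(z)\neq0$ for all $z\in\C$ with $|z|\ge\eps$. This is an open condition. It means that $\Phi$ has order $-\nu_j$ at $p_j$ and no other zeros or poles in $N_\eps$. The points of weight at least $2$ are the ends. Points of weight $-1$ are branch points; they will appear only in an intermediate step.

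The \emph{period map} $\Pcal(\lambda)$ is the list of the vectors $\Im\Res_{p_j}\Phi\in\R^3$ over all ends. If $\eps=0$ we omit one end, since the residues add up to zero. A datum is a \emph{solution} if $\Pcal(\lambda)=0$. Then $X_\lambda=\Re\int\Phi$ is well defined on $N_\eps$ minus the ends. (If $\eps>0$, then $X_\lambda\circ\Igot-X_\lambda$ is constant, and it vanishes because $\Igot$ is an involution.) A solution is \emph{regular} if $\Pcal$ is a submersion at $\lambda$, with $\eps$ and the weights fixed. The regular solutions form a real analytic manifold.

\subsection{Double normals}
A \emph{double normal} of an immersion $X$ is a pair of distinct points $q_+,q_-$ at which the tangent planes are parallel and
\[
X(q_+)-X(q_-)=D\,\mathbf n,
\]
where $\mathbf n$ is a unit normal to these planes. The real number $D$ is the \emph{gap}. These conditions are four equations in the four real unknowns $q_\pm$. The double normal is \emph{nondegenerate} if their Jacobian is invertible. It then persists under perturbations of $X$, and for $X=X_\lambda$ its gap depends real analytically on $\lambda$. When $D=0$, nondegeneracy forces the second fundamental forms of the two sheets to differ.

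We distinguish three \emph{kinds} of double normals of $X_\lambda$:
\begin{itemize}
\item[(O)] $\eps=0$, and the Gauss map takes opposite values at $q_+$ and $q_-$.
\item[(E)] $\eps=0$, and the Gauss map takes equal values at $q_+$ and $q_-$.
\item[(P)] $\eps>0$.
\end{itemize}

\begin{definition}
A regular solution $\lambda_0$ with zero-free spinor is \emph{touching} if it has a nondegenerate double normal, away from the points $p_j$, whose gap takes both signs on the solutions in every neighborhood of $\lambda_0$. The kind of $\lambda_0$ is that of this double normal.
\end{definition}

\begin{lemma}\label{lem:path}
Suppose that a path of regular solutions with zero-free spinors carries a continuous family of nondegenerate double normals whose gap takes both signs. Then the path contains a touching solution of the same kind.
\end{lemma}

\begin{proof}
Suppose not. Near each point of the path, the gap is a real analytic function on the manifold of solutions. Its germ is identically zero, or nonnegative and not identically zero, or nonpositive and not identically zero. By the identity principle each alternative is an open condition along the path. Hence a single one holds everywhere, a contradiction.
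\end{proof}

\section{Attaching handles at a point of self-tangency}\label{sec:handles}

This section contains the main analytic step in the proof of Theorem \ref{th:main}.

\begin{lemma}\label{lem:handles}
Let $\lambda_0$ be a touching solution whose weights $\nu_1,\ldots,\nu_k$ are all at least $2$, and let $n\ge1$. Let $N$ be the closed surface with $\chi(N)=\chi(N_\eps)-2n$ that is orientable if $\lambda_0$ has kind {\rm(O)} and non-orientable otherwise. Then $N$ minus $k$ points admits a complete minimal immersion into $\R^3$ of finite total curvature whose ends have multiplicities $\nu_1-1,\ldots,\nu_k-1$.
\end{lemma}

\begin{proof}
Lift $q_\pm$ to $\{|z|\ge\eps\}\subset\cp^1$ and join them by an arc $\gamma$ that avoids the poles of $\Phi$. For every datum $\lambda$ near $\lambda_0$, solution or not, $X_\lambda$ is defined near $\gamma$ and has a nondegenerate double normal $q_\pm(\lambda)$ with gap $D(\lambda)$. After a rotation depending smoothly on $\lambda$, we have $\mathbf n=e_3$.

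Choose local coordinates $w_\pm$ centered at $q_\pm(\lambda)$, each holomorphic or antiholomorphic in $z$, such that the corresponding spinor has normal $\pm e_3$ at $q_\pm(\lambda)$. After a holomorphic change of these coordinates, the two spinors are
\begin{equation}\label{eq:normal}
f_\lambda^+=\big(1,\ \alpha w_++O(w_+^2)\big),\qquad
f_\lambda^-=\big(\beta w_-+O(w_-^2),\ 1\big).
\end{equation}
All of this depends smoothly on $\lambda$ and is defined near closed discs $\Delta_\pm=\{|w_\pm|\le\delta\}$. We take $\delta$ so small that these discs embed disjointly in $N_\eps$ and contain no ends. By \eqref{eq:X}, the horizontal coordinate $X_1+iX_2$ equals $\bar w_+$ and $-w_-$ on the two sheets, up to a common constant and terms of third order. The quadratic parts of the heights are $\Re(\alpha w_+^2)$ and $\Re(\beta w_-^2)$. Since $D(\lambda_0)=0$, nondegeneracy gives
\begin{equation}\label{eq:nondeg}
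\alpha\neq\bar\beta\quad\text{at }\lambda_0 .
\end{equation}

The passage from $\psi$ to $f_\lambda^\pm$ is a real linear operation $L_\pm$. It consists of multiplication by a nowhere vanishing holomorphic function, possibly the map $iJ$, and a matrix in $SU(2)$. We apply it to other spinors as well.

Let $T=(T_+,T_-)$, where $T_\pm$ is $\C^2$-valued, holomorphic for $|w_\pm|\ge\delta/2$, and zero at infinity. Let $\|T\|$ be its sup norm on the circles $|w_\pm|=\delta/2$. Since $H^1(\cp^1,\Ocal(d))=0$, a Cauchy integral gives a holomorphic section $P_T$ of $\Ocal(d)^2$ outside the discs $|w_\pm|<\delta/2$ such that $L_\pm P_T-T_\pm$ extends holomorphically to $\Delta_\pm$. It is real linear in $T$ and smooth in $\lambda$. Put $\psi_T=\psi+P_T+P_T^*$. Then $\Re\big(\sigma(\psi_T)\rho\,dz\big)$ descends to $N_\eps$ minus the two smaller discs. Outside $\Delta_\pm$ we have $\psi_T-\psi=O(\|T\|)$, and on $\Delta_\pm$
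\begin{equation}\label{eq:fpm}
f^\pm:=L_\pm\psi_T=f_\lambda^\pm+T_\pm+K_\pm T,
\end{equation}
where $K_\pm T$ is holomorphic on $\Delta_\pm$ and bounded by a constant times $\|T\|$.

We now describe the necks. Let $x_1,\ldots,x_n$ be the zeros of the Hermite polynomial $H_n$. They are real and simple, and the equation $H_n''-2xH_n'+2nH_n=0$ gives
\begin{equation}\label{eq:Hermite}
\sum_{l\neq j}\frac1{x_j-x_l}=x_j,\qquad j=1,\ldots,n .
\end{equation}
By \eqref{eq:nondeg} we can choose $\mu\in\C$ with $\mu^2=-2/(\alpha-\bar\beta)$ at $\lambda_0$. Let $A,B,c\in\C^n$ vary near the point
\begin{equation}\label{eq:base}
A_j=\mu x_j,\qquad B_j=-\overline{\mu x_j},\qquad c_j=1 .
\end{equation}
For small $t>0$ put $a_j=tA_j$, $b_j=tB_j$, and $\kappa_j=t^2c_j$. Remove from $N_\eps$ the discs $|w_+-a_j|<|\kappa_j|$ and $|w_--b_j|<|\kappa_j|$, and glue their boundaries by
\begin{equation}\label{eq:glue}
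(w_+-a_j)(w_--b_j)=-\kappa_j^2 .
\end{equation}
This gives a closed conformal surface with Euler characteristic $\chi(N_\eps)-2n$. In kind (O) the coordinates $w_\pm$ induce the same orientation of the sphere, and in kind (E) they induce opposite ones. So the glued surface is homeomorphic to $N$ in all three cases.

In the rest of the proof, each $O(\cdot)$ is uniform in $(\lambda,A,B,c)$, together with its first derivatives in these variables.

\begin{claim}\label{cl:sew}
For small $t$ there is $T$, depending smoothly on the parameters, with $\|T\|=O(t^2)$ and with the following property. The functions $f^\pm$ in \eqref{eq:fpm} are holomorphic outside the removed discs, and the forms $\sigma(f^+)\,dw_+$ and $\sigma(f^-)\,dw_-$ agree under \eqref{eq:glue}. Moreover,
\begin{equation}\label{eq:expand}
\begin{aligned}
f^+&=f^+_\lambda+\sum_{l}\frac{\kappa_l}{w_+-a_l}\big((0,1)+O(t)\big)+O(t^2),\\
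f^-&=f^-_\lambda-\sum_{l}\frac{\kappa_l}{w_--b_l}\big((1,0)+O(t)\big)+O(t^2).
\end{aligned}
\end{equation}
\end{claim}

\begin{proof}
Fix $r>0$ much smaller than the distances between the points $\mu x_j$. We look for bounded holomorphic maps $F_j,G_j\colon\{|\zeta|<r\}\to\C^2$, and set $T_\pm=\sum_jT_{\pm,j}$ with
\[
T_{+,j}=\frac{\kappa_j}{w_+-a_j}\,G_j\Big(\frac{-\kappa_j^2}{t(w_+-a_j)}\Big),\qquad
T_{-,j}=\frac{-\kappa_j}{w_--b_j}\,F_j\Big(\frac{-\kappa_j^2}{t(w_--b_j)}\Big).
\]
We require
\begin{equation}\label{eq:FG}
F_j(\zeta)=(f^+-T_{+,j})(a_j+t\zeta),\qquad G_j(\zeta)=(f^--T_{-,j})(b_j+t\zeta).
\end{equation}
The first of these equations reads
\[
F_j(\zeta)=(f^+_\lambda+K_+T)\big(t(A_j+\zeta)\big)
+\sum_{l\ne j}\frac{tc_l}{A_j-A_l+\zeta}\,G_l\Big(\frac{-t^2c_l^2}{A_j-A_l+\zeta}\Big),
\]
and the second is analogous. So \eqref{eq:FG} is a real affine fixed point equation in a Banach space. It depends smoothly on $(t,\lambda,A,B,c)$ up to $t=0$, and its linear part has norm $O(t)$. It therefore has a unique solution, smooth in the parameters. By \eqref{eq:normal} we have $F_j=(1,0)+O(t)$ and $G_j=(0,1)+O(t)$, which gives \eqref{eq:expand}. One more iteration gives
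\begin{equation}\label{eq:FG0}
F_j(0)=(1,tU_j^+)+O(t^2),\qquad G_j(0)=(tU_j^-,1)+O(t^2),
\end{equation}
where
\[
U_j^+=\alpha A_j+\sum_{l\neq j}\frac{c_l}{A_j-A_l},\qquad
U_j^-=\beta B_j-\sum_{l\neq j}\frac{c_l}{B_j-B_l}.
\]
Under \eqref{eq:glue}, equations \eqref{eq:FG} yield $f^+=\kappa_j(w_+-a_j)^{-1}f^-$ near the $j$-th circle. Since $dw_-=\kappa_j^2(w_+-a_j)^{-2}dw_+$, the two forms agree.
\end{proof}

Let $\Theta$ be the resulting closed $\R^3$-valued $1$-form on $N$ minus the ends; it is the real part of the glued form. By \eqref{eq:expand}, the first component of $f^+$ and the second component of $f^-$ are $1+O(t)$. Outside $\Delta_\pm$, the spinor $\psi_T$ is close to the zero-free spinor $\psi$. So if $\Theta$ is exact, its primitive is an immersion with the required ends.

Cutting along the $n$ glued circles leaves a sphere or a projective plane with holes, whose real homology is generated by the boundary curves. It thus suffices to make the periods of $\Theta$ vanish on three families of loops:
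\begin{itemize}
\item the loops around the ends (all but one, if $\eps=0$);
\item the glued circles;
\item loops $\Gamma_1,\ldots,\Gamma_n$, where $\Gamma_j$ follows $\gamma$ from $\Delta_-$ to $\Delta_+$, goes to the point $w_+=a_j+\kappa_j$, which is glued to $w_-=b_j-\kappa_j$, and returns within $\Delta_-$.
\end{itemize}

\begin{claim}\label{cl:periods}
The periods of $\Theta$ around the ends vanish if and only if an equation of the form
\begin{equation}\label{eq:E1}
\Pcal(\lambda)+O(t^2)=0
\end{equation}
holds. The period on the $j$-th glued circle vanishes if and only if equations of the form
\begin{equation}\label{eq:E2}
\Im c_j+O(t^2)=0,\qquad c_jU_j^++\overline{c_jU_j^-}+O(t)=0
\end{equation}
hold. The period $Y_j=\int_{\Gamma_j}\Theta$ satisfies
\begin{align}
Y_{j,1}+iY_{j,2}&=t\,(\bar A_j+B_j)+O(t^2),\label{eq:Yh}\\
Y_{j,3}&=D(\lambda)+4t^2\log t\ \Re\Big(c_j+\sum_{l}c_l\Big)+O(t^2).\label{eq:Yv}
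\end{align}
\end{claim}

\begin{proof}
The first assertion follows from $\|T\|=O(t^2)$.

On the $j$-th circle write $f^+=F_j+T_{+,j}$. The first summand is holomorphic inside the circle. The second is holomorphic outside it and vanishes at infinity. So only the mixed term contributes to the integral, and \eqref{eq:FG0} gives
\begin{align*}
\frac1{2\pi i}\oint\sigma(f^+)\,dw_+&=2\kappa_j\big(\sigma(F_j(0),G_j(0))+O(t^2)\big)\\
&=2\kappa_j\Big(\big(t(U_j^--U_j^+),\ it(U_j^-+U_j^+),\ 1\big)+O(t^2)\Big).
\end{align*}
The period vanishes when this vector is real. Dividing the first two components by $t^3$ and the third by $t^2$ gives \eqref{eq:E2}.

Choose the part of $\Gamma_j$ in $\Delta_+$ to stay at distance at least $rt/2$ from all the $a_l$, except for a final straight segment ending at $a_j+\kappa_j$. We may take it with bounded winding about each $a_l$ and with
\[
\int\frac{|dw_+|}{|w_+-a_l|}=O(|\log t|),\qquad \int\frac{|dw_+|}{|w_+-a_l|^2}=O(t^{-2}).
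\]
Write $f^+=(f_1,f_2)$, let $g$ be the second component of $f_\lambda^+$, and put $S=\sum_l|w_+-a_l|^{-1}$. Along this path, \eqref{eq:expand} gives
\begin{gather*}
f_1^2=1+O(t^2+t^3S),\qquad f_2^2=g^2+O(t^2+t^3S+t^4S^2),\\
f_1f_2=g+\sum_l\frac{\kappa_l}{w_+-a_l}+O(t^2+t^3S).
\end{gather*}
Every remainder integrates to $O(t^2)$. The same holds for the derivatives in the parameters, if we use $w_+-a_j$ as the variable on the final segment. The endpoint is at distance comparable to $t^2$ from $a_j$, and comparable to $t$ from the other $a_l$. Hence
\[
2\,\Re\int\sum_l\frac{\kappa_l\,dw_+}{w_+-a_l}=2t^2\log t\ \Re\Big(c_j+\sum_lc_l\Big)+O(t^2).
\]
The part of $\Gamma_j$ in $\Delta_-$ is treated in the same way. It contributes the same logarithmic term, because both the sign in \eqref{eq:expand} and the direction of the path are reversed. Finally, the unperturbed form contributes the difference of the values of $X_\lambda$ at $w_+=a_j+\kappa_j$ and $w_-=b_j-\kappa_j$. Its horizontal part is $\bar a_j+b_j+O(t^2)$ and its vertical part is $D(\lambda)+O(t^2)$. This proves \eqref{eq:Yh} and \eqref{eq:Yv}.
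\end{proof}

We first solve all the equations except $Y_{1,3}=0$. Consider the system formed by \eqref{eq:E1}, \eqref{eq:E2}, and
\[
\frac{Y_{j,1}+iY_{j,2}}{t}=0\quad(1\le j\le n),\qquad
\frac{Y_{j,3}-Y_{1,3}}{4t^2\log t}=0\quad(2\le j\le n),\qquad \Re c_1=1 .
\]
The term $D(\lambda)$ cancels in the differences. As $t\to0$, the system converges in $C^1$ to one equivalent to
\begin{equation}\label{eq:limit}
\Pcal(\lambda)=0,\quad c_j=1,\quad B_j=-\bar A_j,\quad
(\alpha-\bar\beta)A_j+2\sum_{l\ne j}\frac1{A_j-A_l}=0 .
\end{equation}
By \eqref{eq:Hermite} and the choice of $\mu$, the point \eqref{eq:base} with $\lambda=\lambda_0$ solves \eqref{eq:limit}. The derivative of the last group of equations with respect to $A$ at this point is
\[
\dot A\longmapsto(\alpha-\bar\beta)\Big(\dot A_j+\sum_{l\neq j}\frac{\dot A_j-\dot A_l}{(x_j-x_l)^2}\Big)_{j=1,\ldots,n}.
\]
The operator in parentheses is the identity plus a positive semidefinite one, so this map is invertible.

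Since $\lambda_0$ is regular, we can use coordinates $\lambda=(\lambda',\lambda'')$ with $\lambda''=\Pcal(\lambda)$ and $\lambda'$ in a small ball. The Jacobian of the limit system with respect to $(\lambda'',c,B,A)$ is block triangular with invertible diagonal blocks. The implicit function theorem gives a solution of the system for all small $t>0$ and all $\lambda'$ in a fixed smaller ball. It is continuous in $(t,\lambda')$, and $\lambda''\to0$ uniformly as $t\to0$.

Along this solution, \eqref{eq:Yv} shows that $Y_{1,3}\to D(\lambda',0)$ uniformly as $t\to0$. Since $\lambda_0$ is touching, $D(\lambda',0)$ takes both signs in the ball. For each small $t$, the intermediate value theorem gives $\lambda'$ with $Y_{1,3}=0$. All the periods of $\Theta$ then vanish.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

The diffeomorphisms of $N$ act transitively on ordered $k$-tuples of distinct points, so the position and the order of the ends play no role. We call a list $m=(m_1,\ldots,m_k)$ \emph{good} for a given kind if there is a touching solution of that kind with weights $m_j+1$. In view of Lemma \ref{lem:handles}, our main task is to show that almost all lists satisfying (i) are good for all three kinds. This is done in Steps 2 to 6.

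\medskip
\noindent{\bf Step 1: The conditions are necessary.}
The total curvature is congruent to $2\pi\chi(N)$ modulo $4\pi$. If $N$ is orientable, this holds because it equals $-4\pi$ times the degree of the Gauss map. If not, it is the theorem of Meeks \cite{Meeks}. By \eqref{eq:JM}, the sum $\sum_j(m_j+1)$ is even, which is (i).

The area of the surface in a ball of radius $R$ is $(\sum_jm_j+o(1))\pi R^2$. For the list $(1)$, the monotonicity formula shows that the surface is a plane. For the list $(1,1)$, it shows that the surface has no double point. The surface is then properly embedded, hence orientable, and it is a catenoid by \cite{Schoen}. This gives (ii).

\medskip
\noindent{\bf Step 2: Enlarging the ends.}

\begin{claim}\label{cl:ends}
A list that is good for some kind remains good for that kind after each of the following operations: increasing one entry by $2$, appending an entry $1$, and appending two entries $2,2$.
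\end{claim}

\begin{proof}
Let $\lambda_0$ be a touching solution, possibly with points of weight $-1$. Let $p$ be either one of its points $p_j$, of weight $\nu$, or a new point with $|p|>\eps$ distinct from $q_\pm$, in which case we put $\nu=0$. Set $r=2$ if $\nu=-1$, and $r=1$ otherwise. We first show that there is a touching solution of the same kind in which the weight $\nu$ is replaced by $\nu+2r$.

Replacing $\psi$ by $\ell_p^r\psi$ and $\nu$ by $\nu+2r$ does not change $\Phi$. This maps the old data to the new ones, and solutions to solutions. Let $\tilde\lambda_0$ be the image of $\lambda_0$, and let $\psi,\rho$ refer to $\lambda_0$. We vary $\tilde\lambda_0$ by adding to $\ell_p^r\psi$ a multiple of a spinor $\theta$ from the new space. The value $\theta(p)\in\C^2$ can be prescribed: if $\eps>0$, take $\theta=Q+Q^*$ with $Q$ a polynomial that has the given value at $p$ and vanishes at $\Igot(p)$.

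If $\nu\ge2$, there is no new period condition, so $\tilde\lambda_0$ is regular. In this case we choose $\theta(p)=J\psi(p)$.

If $\nu\le0$, there is a new residue at $p$, which vanishes on all the old data. The function $\rho\,\ell_p^{-r}$ has a simple pole at $p$. So for $\theta(p)=a\psi(p)+bJ\psi(p)$, the derivative of the new residue is
\[
2\Res_p\big(\sigma(\psi,\theta)\rho\,\ell_p^{-r}dz\big)=C\big(a\,\sigma(\psi(p))+b\,h(\psi(p))\big),\qquad C\ne0 .
\]
Its imaginary part covers $\R^3$ as $(a,b)$ varies in $\C^2$. Hence $\tilde\lambda_0$ is regular. In this case we choose $a=0$ and $b=1/C$, so that this imaginary part vanishes.

In both cases $\det(\psi(p),\theta(p))\ne0$. Since $\lambda_0$ is regular, we can add to $\theta$ a variation of the old datum to obtain a vector tangent to the manifold of new solutions. Hence there is a smooth family of new solutions $\tilde\lambda(\lambda,\tau)$, defined for old solutions $\lambda$ near $\lambda_0$ and small real $\tau$, which equals the image of $\lambda$ at $\tau=0$ and has this vector as its $\tau$-derivative at $(\lambda_0,0)$. Its spinor has the form
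\[
\tilde\psi=\ell_{p(\lambda,\tau)}^{\,r}\psi_\lambda+\tau\,\theta_{\lambda,\tau},\qquad \theta_{\lambda_0,0}(p)=\theta(p).
\]
For $\tau\ne0$, the function $\det(\psi_\lambda,\tilde\psi)=\tau\det(\psi_\lambda,\theta_{\lambda,\tau})$ has no zeros in a fixed neighborhood of $p$. Away from $p$, the spinor $\tilde\psi$ has no zeros by continuity. So $\tilde\psi$ is zero-free. Now take a short path of old solutions near $\lambda_0$ on which the gap changes sign. For a small fixed $\tau\ne0$, its image under $\tilde\lambda(\cdot,\tau)$ satisfies the hypotheses of Lemma \ref{lem:path}. This proves the assertion.

The cases $\nu\ge2$ and $\nu=0$ give the first two operations. For the third, begin by creating an end $p$ of weight $2$. Next raise its weight to $3$ and add a point $p'$ of weight $-1$, keeping $\psi$ unchanged. This multiplies $\rho$ by $\ell_{p'}/\ell_p$, which equals $1$ when $p'=p$. Computed on a fixed small circle around $p$, the period at $p$ is smooth in $p'$ up to $p'=p$. By regularity, a short path on which the gap changes sign persists for $p'\neq p$ close to $p$. Lemma \ref{lem:path} then gives a touching solution with the extra weights $3$ and $-1$. Finally, the case $\nu=-1$ turns these into $3$ and $3$.
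\end{proof}

\noindent{\bf Step 3: Flat solutions.}
Let $x$ be a rational function on $\cp^1$ with poles $p_1,\ldots,p_k$ of orders $m_1,\ldots,m_k$, and suppose that all the zeros $o_1,\ldots,o_d$ of $dx$ are double, with $d\ge1$. Take a M\"obius coordinate $z$ in which $o_1=0$ and the $p_j$ are finite. Then
\[
dx=s^2\rho\,dz,
\]
where $\rho$ is as in \eqref{eq:Phi} with $\eps=0$ and $\nu_j=m_j+1$, and $s$ is a section of $\Ocal(d)$ with simple zeros at the $o_i$. By \eqref{eq:X}, the spinor $(s,0)$ describes the branched cover $\bar x$ of the horizontal plane.

\begin{claim}\label{cl:horizontal}
The map $(s,p_1,\ldots,p_k)\mapsto\big(\Res_{p_j}(s^2\rho\,dz)\big)_{j<k}\in\C^{k-1}$ is a submersion at this point. This remains true when it is restricted to the sections $s$ that vanish at $0$.
\end{claim}

\begin{proof}
The source has complex dimension $d+1+k$, so we must show that the kernel of the differential has dimension at most $d+2$. A variation of $(s,p_1,\ldots,p_k)$ is determined by the variation it induces on $s^2\rho\,dz$. For an element of the kernel, the induced variation has no residues. It thus equals $d\dot x$ for a rational function $\dot x$ with $\dot x(o_1)=0$. The poles of $\dot x$ have order at most $m_j+1$, and $d\dot x$ vanishes at every $o_i$. If we impose the $d-1$ further conditions $\dot x(o_i)=0$, then $\dot x/dx$ is a holomorphic vector field on $\cp^1$. So the kernel has dimension at most $(d-1)+3$.

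Translations of $z$ give an element of the kernel with $\dot s(0)\neq0$. This proves the second assertion.
\end{proof}

For the vertical periods we assume the following condition, which will be checked in each example.
\begin{itemize}
\item[(R)] As $v$ ranges over the sections of $\Ocal(d)$, the vectors $\big(\Im\Res_{p_j}(sv\rho\,dz)\big)_{j<k}$ cover $\R^{k-1}$. If $d=2$, the sections with $v(o_1)=0$ suffice.
\end{itemize}
The forms $sv\rho\,dz$ are exactly the meromorphic $1$-forms that vanish at all the $o_i$ and have poles only at the $p_j$, of order at most $m_j+1$. The condition $v(o_1)=0$ asks for at least a double zero at $o_1$.

A \emph{height} for $x$ is a primitive $V$ of a meromorphic $1$-form that has poles only at the $p_j$, of order at most $m_j+1$ and with real residues. Thus $\Re V$ is single valued. We define $v$ by $dV=2sv\rho\,dz$, and consider two classes of heights.
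\begin{itemize}
\item[(a)] $dV$ has a simple zero at every $o_i$. Then $v$ is a section of $\Ocal(d)$ with no zero in common with $s$.
\item[(b)] $d=2$, $dV$ has a simple zero at $o_2$ and no zero at $o_1$, and $\Res_{o_1}(dV^2/dx)=0$.
\end{itemize}
In class (b) we choose $z$ with $o_2=\infty$. Then $s=Az$ with $A\neq0$, and $v$ is the sum of $v_{-1}/z$, with $v_{-1}\ne0$, and a polynomial of degree exactly $2$. Moreover $\Res_0(v^2\rho\,dz)=0$. After multiplying $V$ by a positive number, we may assume $|v_{-1}|=|A|$.

\medskip
\noindent{\bf Step 4: Deforming the flat solutions.}
A height of class (a) resolves all the branch points of $x$ and produces a sphere. A height of class (b) replaces the branch point $o_1$ by a small M\"obius strip and produces a projective plane.

\begin{claim}\label{cl:deform}
Assume {\rm(R)}. Let $V_\theta$ be a continuous path of heights on a compact interval, all of class {\rm(a)} or all of class {\rm(b)}. For each small $\tau>0$ there is a path of regular solutions with weights $m_j+1$ and zero-free spinors, with $\eps=0$ in class {\rm(a)} and $\eps=\sqrt\tau$ in class {\rm(b)}. As $\tau\to0$, their ends converge to the poles of $x$ and
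\begin{equation}\label{eq:flatlimit}
\psi=\big(s+o(1),\ \tau(v_\theta+o(1))\big).
\end{equation}
The convergence is uniform in $\theta$. It is uniform on $\cp^1$ in class {\rm(a)}, and locally uniform on $\cp^1\setminus\{0\}$ in class {\rm(b)}.
\end{claim}

\begin{proof}
In class (a), take $P=(s',\tau v')$, with $(s',v')$ and the $p_j$ variable. The period conditions are equivalent to
\[
\Res_{p_j}(s'^2\rho\,dz)+\tau^2\,\overline{\Res_{p_j}(v'^2\rho\,dz)}=0,\qquad \Im\Res_{p_j}(s'v'\rho\,dz)=0\qquad(j<k).
\]
At $\tau=0$ they hold for $(s,v_\theta)$, and they are submersive there by Claim \ref{cl:horizontal} and (R). The implicit function theorem, applied in the directions orthogonal to the kernel of the differential, gives the path. The spinors are zero-free because $s$ and $v_\theta$ have no common zero.

In class (b), take $P=(\eps b+s',\ \eps^2v')$, where $b\in\C$, $s'=A'z+C'z^2$, and $v'$ is a polynomial of degree at most $2$. For $\eps>0$ this parametrizes all the polynomials $P$. The spinor $\psi=P+P^*$ has components
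\[
\psi_1=\eps b+s'-\frac{i\eps^3}{z}\,\overline{v'(\Igot(z))},\qquad
\psi_2=\eps^2\tilde v-\frac{i\eps^3\bar A'}{z^2}+\frac{i\eps^5\bar C'}{z^3},
\]
where $\tilde v=v'+i\bar b/z$. For $z=\eps\zeta$, with $\zeta$ in a fixed annulus, this gives
\begin{align*}
\psi_1&=\eps(b+A'\zeta)+O(\eps^2),\\
\psi_2&=\eps\Big(\frac{i\bar b}{\zeta}-\frac{i\bar A'}{\zeta^2}\Big)+\eps^2\Big(v'(0)+\frac{i\bar C'}{\zeta^3}\Big)+O(\eps^3),\\
\rho&=1+\eps\big(\rho_1\zeta-\bar\rho_1/\zeta\big)+O(\eps^2),\qquad \rho_1=\textstyle\sum_j\nu_j/p_j .
\end{align*}
The involution $\Igot$ preserves the oriented circle $|z|=\eps$, so the integral of $\Phi$ over this circle is real. By the residue theorem, we may use it in place of the period at $p_k$. Since $\Phi_1+i\Phi_2=-2\psi_2^2\rho\,dz$, it vanishes if and only if the following two integrals do:
\begin{align*}
\frac1{2\pi i}\oint\psi_1\psi_2\,\rho\,dz&=i\eps^3\big(|b|^2-|A'|^2+O(\eps)\big),\\
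\frac1{2\pi i}\oint\psi_2^2\,\rho\,dz&=\eps^4\big(2i\bar b\,v'(0)-\bar b^2\rho_1+O(\eps)\big).
\end{align*}
The expression in parentheses in the first line is real. Divide these two equations by $i\eps^3$ and $\eps^4$, and divide the vertical periods at $p_1,\ldots,p_{k-1}$ by $\eps^2$. The system then extends smoothly to $\eps=0$, where it reads
\[
\Res_{p_j}(s'^2\rho\,dz)=0,\quad |b|^2=|A'|^2,\quad 2i\bar b\,v'(0)=\bar b^2\rho_1,\quad \Im\Res_{p_j}(s'\tilde v\rho\,dz)=0,
\]
for $j<k$. The third equation says that $\Res_0(\tilde v^2\rho\,dz)=0$. So $s'=s$ and $\tilde v=v_\theta$ solve the limit system.

The limit system is triangular in the variables $(s',p_1,\ldots,p_k)$, $b$, $v'(0)$, $v'-v'(0)$. Its diagonal blocks are surjective, the first by Claim \ref{cl:horizontal} and the last by (R). As before, we obtain a path of regular solutions satisfying \eqref{eq:flatlimit}.

It remains to check that $\psi$ is zero-free. Away from $0$ this follows from \eqref{eq:flatlimit}, since $s$ and $v_\theta$ have no common zero there. If $R$ is large and $\delta$ is small, then $\psi_1\ne0$ for $R\eps\le|z|\le\delta$, because the term $A'z$ dominates. For $\eps\le|z|\le R\eps$, the spinor $\psi/\eps$ converges to
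\[
\big(b+A\zeta,\ i(\bar b\zeta-\bar A)/\zeta^2\big),\qquad |b|=|A|.
\]
The two components vanish only at $-b/A$ and $b/A$ respectively, and these points are distinct.
\end{proof}

\noindent{\bf Step 5: Finding the tangencies.}

\begin{claim}\label{cl:tangency}
In the situation of Claim \ref{cl:deform}, let $q_\pm=q_\pm(\theta)$ be distinct points depending continuously on $\theta$, with $x(q_+)=x(q_-)\ne\infty$ and $dx(q_-)\ne0$. Suppose that $\Re V_\theta(q_+)-\Re V_\theta(q_-)$ takes both signs, and that one of the following conditions holds for all $\theta$.
\begin{itemize}
\item[\rm(T1)] $dx(q_+)\neq0$, the function $dV_\theta/dx$ takes equal values at $q_\pm$, and $d^2V_\theta/dx^2$ takes different values there.
\item[\rm(T2)] $q_+=o_d$.
\end{itemize}
Then $(m_1,\ldots,m_k)$ is good. In class {\rm(a)}, the kind is {\rm(E)} under {\rm(T1)} and {\rm(O)} under {\rm(T2)}. In class {\rm(b)}, the kind is {\rm(P)}.
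\end{claim}

\begin{proof}
Consider the immersions $X$ given by Claim \ref{cl:deform}. By \eqref{eq:X} and \eqref{eq:flatlimit}, up to a translation,
\[
X_1+iX_2=\bar x+o(1),\qquad X_3=\tau\big(\Re V_\theta+o(1)\big)
\]
near $q_\pm$, with all derivatives. We look for a double normal $(q',q)$ near $(q_+,q_-)$. The unit normal at $q$ tends to $e_3$. So the condition that $X(q')-X(q)$ be normal at $q$ converges in $C^1$ to the equation $x(q')=x(q)$.

The Gauss map is determined by $g=\psi_2/\psi_1$, and $g/\tau\to v_\theta/s=\frac12\,dV_\theta/dx$. Under (T1) we ask for equal normals, that is, $g(q')/\tau=g(q)/\tau$. The limit system is
\[
x(q')=x(q),\qquad \frac{dV_\theta}{dx}(q')=\frac{dV_\theta}{dx}(q),
\]
and $(q_+,q_-)$ is a nondegenerate solution by hypothesis. Under (T2) we ask for opposite normals, that is, $\tau/g(q')=-\tau\,\overline{g(q)}$. The limit system is
\[
x(q')=x(q),\qquad (s/v_\theta)(q')=0 .
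\]
Again $(q_+,q_-)$ is a nondegenerate solution, because $s/v_\theta$ has a simple zero at $o_d$ and $dx(q_-)\ne0$.

For small $\tau$ we thus obtain a continuous family of nondegenerate double normals, with gap $\tau\big(\Re V_\theta(q_+)-\Re V_\theta(q_-)+o(1)\big)$. Lemma \ref{lem:path} applies.
\end{proof}

If a height $V$ is a rational function and $V(q_+)\ne V(q_-)$, then the path $V_\theta=e^{i\theta}V$, $0\le\theta\le2\pi$, with $q_\pm$ fixed, gives the required change of sign. We use this in all the cases below but one.

\medskip
\noindent{\bf Step 6: The basic lists.}

\begin{claim}\label{cl:basic}
The lists $(5)$, $(1,3)$, and $(2,2)$ are good for all three kinds. The list $(1,1,1)$ is good for kinds {\rm(E)} and {\rm(P)}, and $(1,1,1,1)$ is good for kind {\rm(O)}.
\end{claim}

\begin{proof}
The hypotheses in Steps 3 to 5 do not depend on the coordinate on $\cp^1$. We check them in a convenient coordinate $u$.

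\smallskip
\emph{The lists $(5)$, $(1,3)$, and $(2,2)$.} Let $c=\sqrt3-2$, so that $c<0$ and $c^2+4c+1=0$. We use the following functions, with $o_2=1$ in each case.
\[
\renewcommand{\arraystretch}{1.9}
\begin{array}{c|c|c|c|c}
m & x & o_1 & V_a & V_b\\ \hline
(5) & 3u^5-10u^3+15u & -1 & u^3-3u & (u-1)^2\\
(1,3)& u^3-6u-\dfrac3u & -1 & u+\dfrac1u & u^2+\dfrac2u\\
(2,2)& \dfrac{(u-1)^3(u+c^2)}{u^2} & c & \dfrac{(u-1)^2(u-c)^2}{u^2} & \dfrac{(u-1)^2(6u+c^2-c)}{u^2}
\end{array}
\]
In the three rows, $dx/du$ equals
\[
15(u^2-1)^2,\qquad \frac{3(u^2-1)^2}{u^2},\qquad \frac{2(u-1)^2(u-c)^2}{u^3}.
\]
Condition (R) is empty for $(5)$. For the other two lists, use the complex multiples of $(u+1)^2(u-1)u^{-2}du$ and $(u-c)^2(u-1)u^{-3}du$. Their residues at $0$ are $-1$ and $-(2c+1)\neq0$.

Differentiation shows that $V_a$ has class (a), and that $dV_b$ has a simple zero at $1$. The form $dV_b^2/dx$ is a constant multiple of
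\[
\frac{du}{(u+1)^2},\qquad \frac{(u+1+1/u)^2\,du}{(u+1)^2},\qquad \frac{W(u)^2\,du}{u^3(u-c)^2},
\]
respectively, where $W(u)=3u^2+3u+c^2-c$. Each of these has a double pole without residue at $o_1$. For the last one, this follows from $2cW'(c)=3W(c)=6c(2c+1)\neq0$. So $V_b$ has class (b).

For (T2), note that $x-x(1)$ equals
\[
(u-1)^3(3u^2+9u+8),\qquad \frac{(u-1)^3(u+3)}{u},\qquad \frac{(u-1)^3(u+c^2)}{u^2}.
\]
Take $q_+=1$, and let $q_-$ be a simple zero of this function: a non-real number, $-3$, and $-c^2$, respectively. The solutions $u\neq1$ of $V_a(u)=V_a(1)$ in the three rows are $-2$, none, and $c$. Those of $V_b(u)=V_b(1)$ are none, $-2$, and $(c-c^2)/6$. None of them equals $q_-$. By Claim \ref{cl:tangency}, the three lists are good for kinds (O) and (P).

For kind (E) we verify (T1) with $V=V_a$. In the first two rows, $x$ and $V$ are odd. Let $q_\pm=\pm q$, where $q\neq0$ is a zero of $x$. The function $dV/dx$ is a constant multiple of $1/(u^2-1)$, so it is even. The function $d^2V/dx^2$ is odd and does not vanish at $q$. Also $V(q)\neq0$, because $x$ does not vanish where $u^2=3$ in the first row, nor where $u^2=-1$ in the second. Hence $V(q_+)\ne V(q_-)$.

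In the third row take $q_\pm=\pm\sqrt c$. The odd part of $x$ is $(c^2-3)u+(3c^2-1)/u$. It vanishes at $q_\pm$ since $c^3+3c^2-3c-1=(c-1)(c^2+4c+1)$. Put $y=(u-1)(u-c)/u$. Then $V=y^2$ and $dx=2y^2du/u$, so $dV/dx=(u-c/u)/y$. This vanishes at $q_\pm$, and $d^2V/dx^2=u/y^3$ at these points. We have $y(q_\pm)=a\pm ib$, where $a,b$ are real with $a^2=-2c$ and $b^2=-4c$. Since $ab\ne0$, the values $V(q_\pm)$ differ. Since $y(q_+)^3+y(q_-)^3=2a(a^2-3b^2)\neq0$, the values of $d^2V/dx^2$ differ too.

\smallskip
\emph{The list $(1,1,1)$.} Let $\omega=e^{2\pi i/3}$. We shall use the formula
\begin{equation}\label{eq:res}
\Res_{\omega^j}\frac{u^l\,du}{(u^3-1)^2}=\frac{l-2}{9}\,\omega^{j(l+1)} .
\end{equation}
Take $x=1/(1-u^3)$, with $o_1=0$ and $o_2=\infty$. By \eqref{eq:res}, the complex multiples of $u^3du/(u^3-1)^2$ give (R).

For $V=u/(1-u^3)$ we have $dV/dx=(1+2u^3)/(3u^2)$. The form $dV^2/dx$ is $u^{-2}du$ times a function of $u^3$, so it has no residue at $0$, and $V$ has class (b). Let $q^3=-1/2$, and take $q_+=q$ and $q_-=\omega q$. At these points $x$ takes equal values and $dV/dx$ vanishes. The nonzero values of $V$, and those of $d^2V/dx^2$, differ by a nontrivial power of $\omega$. So (T1) holds, and the list is good for kind (P).

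For kind (E) we use the path
\[
dV_\theta=\frac{i\,(e^{i\theta}u+e^{-i\theta}u^3)}{(u^3-1)^2}\,du,\qquad q_\pm=e^{i(\theta\pm\pi/3)},\qquad 0\le\theta<\pi/3 .
\]
By \eqref{eq:res} the residues are real, and $V_\theta$ has class (a). On the circle $u=e^{i\varphi}$ we have
\[
x=\frac12+\frac i2\cot\frac{3\varphi}2,\qquad \frac{dV_\theta}{dx}=\frac{2i}3\cos(\varphi-\theta),
\]
from which (T1) follows. We integrate by parts along the arc from $q_-$ to $q_+$, going around the pole $u=1$. The boundary terms cancel and the half residue is imaginary. Hence
\[
\Re V_\theta(q_+)-\Re V_\theta(q_-)=-\frac13\ \mathrm{p.v.}\!\int_{\theta-\pi/3}^{\theta+\pi/3}\cot\frac{3\varphi}2\,\sin(\varphi-\theta)\,d\varphi .
\]
This is negative at $\theta=0$, where the integrand is positive. As $\theta\to\pi/3$ it tends to $+\infty$, since both $\varphi=0$ and $\varphi=2\pi/3$ contribute a positive multiple of $-\log(\pi/3-\theta)$. So Claim \ref{cl:tangency} applies on a compact subinterval.

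\smallskip
\emph{The list $(1,1,1,1)$.} Take
\[
x=\frac{u(u^3-4)}{u^3-1},\qquad dx=\frac{(u^3+2)^2}{(u^3-1)^2}\,du,\qquad V=\frac{u^2}{1-u^3}.
\]
Here $d=3$. By \eqref{eq:res}, the forms $(u^3+2)u^l\,du/(u^3-1)^2$ with $l=0$ and $l=2$ have residues $-\omega^j/3$ and $1/3$ at $\omega^j$. Their complex linear combinations give (R). The form with $l=1$ is $dV$, so $V$ has class (a). Let $o=o_3$, so that $o^3=-2$, and take $q_\pm=\pm o$. Then $x(q_\pm)=2o$, while $V(o)=o^2/3$ and $V(-o)=-o^2$. So (T2) holds, and the list is good for kind (O).
\end{proof}

\noindent{\bf Step 7: Completion of the proof.}
Let $N$ and $m=(m_1,\ldots,m_k)$ be as in the theorem and satisfy (i) and (ii). The lists $(1)$ and $(1,1)$ are realized by the plane and the catenoid. The list $(3)$ is realized on the sphere by Enneper's surface, in every positive orientable genus by \cite{CG,Sato,WW}, on the projective plane by \cite{Meeks}, and on the Klein bottle by \cite{Lopez}. The list $(1,1,1)$ is realized in every positive orientable genus by \cite{Costa,HM}.

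Suppose that $m$ is not $(1)$, $(1,1)$, or $(3)$. The operations of Claim \ref{cl:ends} produce $m$ from a basic list, as follows.
\begin{itemize}
\item If $m$ has an even entry, start from $(2,2)$; this is possible by (i).
\item If $k=1$, start from $(5)$.
\item If $k\ge2$, all the entries are odd, and one is at least $3$, start from $(1,3)$.
\item If all the entries equal $1$, start from $(1,1,1)$; for kind (O) and $k\ge4$, start from $(1,1,1,1)$.
\end{itemize}
By Claims \ref{cl:ends} and \ref{cl:basic}, the list $m$ is good for kinds (E) and (P). It is also good for kind (O), unless $m=(1,1,1)$.

The touching solutions themselves realize $m$ on the sphere and on the projective plane. For each $n\ge1$, Lemma \ref{lem:handles} realizes $m$ on the orientable surface of genus $n$ using kind (O), on the non-orientable surface of genus $2n$ using kind (E), and on the non-orientable surface of genus $2n+1$ using kind (P). Together with the first paragraph of this step, this covers all the cases and proves Theorem \ref{th:main}.

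Corollary \ref{co:curvature} follows from \eqref{eq:JM} with $2r=\sum_j(m_j-1)$, by applying the theorem to the lists $(1,\ldots,1,2r+1)$. \qed

\end{document}
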